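\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Var}{\operatorname{Var}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{On the curvature of non-collapsed steady Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every complete non-compact $\kappa$-noncollapsed steady gradient Ricci soliton of dimension four has bounded curvature.
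On the way, we obtain estimates of the curvature radius and of the entropy which depend only on $\kappa$.
\end{abstract}

\tableofcontents

\section{Introduction}

A steady Ricci soliton $(M,g,f)$ consists of a complete connected Riemannian manifold and a smooth function such that
\begin{equation}
Rc+\Hess f=0. \label{eq:soliton}
\end{equation}
The function $R+|\nabla f|^2$ is constant, and $R\geq 0$ by B.-L. Chen~\cite{Chen}.
If $g$ is not Ricci-flat, then $M$ is non-compact, $R>0$, and we can rescale so that
\begin{equation}
R+|\nabla f|^2=1. \label{eq:normal}
\end{equation}
Following Perelman~\cite{Pe}, we call $(M^4,g)$ $\kappa$-noncollapsed if $|B(x,r)|\geq \kappa r^4$ for every ball on which $|Rm|\leq r^{-2}$.
We denote by $\MM(\kappa)$ the class of four-dimensional $\kappa$-noncollapsed steady solitons which are not Ricci-flat and satisfy (\ref{eq:normal}).

Steady solitons model the Type II singularities of the Ricci flow, and dimension four is the first in which the non-collapsed ones are not classified.
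Their scalar curvature is bounded by (\ref{eq:normal}). Most of the existing theory also needs a bound of the full curvature tensor, and it has been an open problem whether such a bound is automatic. We show that it is.

\begin{theorem}[\textbf{Boundedness of curvature}]
Every non-compact $\kappa$-noncollapsed steady Ricci soliton $(M^4,g,f)$ has bounded curvature.
If it is not Ricci-flat, then for each $k\geq 0$ there is a constant $C_k$, depending on the soliton, such that
\begin{equation}
|\nabla^k Rm|\leq C_k R^{1+\frac k2} \quad \text{on } M. \label{eq:main}
\end{equation}
\label{thm:a}
\end{theorem}

The closest earlier result is due to Chow-Freedman-Shin-Zhang~\cite{CFSZ}, who proved bounded curvature for those steady solitons which are singularity models of closed flows.
Their argument is topological. It excludes infinitely many disjoint ALE bubbles inside one closed four-manifold, and so it does not apply to a general soliton.
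Other estimates need a sign of the Ricci curvature or a decay of $R$ (cf. Cao-Cui~\cite{CaoCui}, Chan~\cite{Chan} and Cao~\cite{Cao}).
Chan-Ma-Zhang~\cite{CMZ1} proved $|Rm|\leq CR$ under the assumption that $|Rm|$ is bounded.
The recent classification results of Deng~\cite{Deng} and Fang~\cite{Fang} concern nonnegative sectional curvature, for which boundedness follows at once from (\ref{eq:normal}).

Theorem~\ref{thm:a} rests on two uniform estimates. Let $\rr$ be the curvature radius of the Ricci flow generated by the soliton, and let $\NN_x(t)$ be the pointed Nash entropy. Both are defined in Section~\ref{sec:pre}.

\begin{theorem}[\textbf{Scalar curvature controls the curvature radius}]
There is a constant $c=c(\kappa)>0$ such that each soliton in $\MM(\kappa)$ satisfies
\begin{equation}
R\geq c\min\{1,\rr^{-2}\}. \label{eq:radius}
\end{equation}
In particular, (\ref{eq:main}) holds on the set $\{R<c\}$ with $C_k=C(k,\kappa)$.
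\label{thm:b}
\end{theorem}

\begin{theorem}[\textbf{Equivalence of the non-collapsing conditions}]
For a steady soliton $(M^4,g,f)$ which is not Ricci-flat, the following are equivalent.
\begin{itemize}
\item[(a).] It is $\kappa$-noncollapsed for some $\kappa>0$.
\item[(b).] $\inf_{t>0}\NN_x(t)>-\infty$ for some point $x$.
\item[(c).] Perelman's functional $\boldsymbol{\nu}(g)=\inf_{\tau>0}\boldsymbol{\mu}(g,\tau)$ is finite.
\end{itemize}
Moreover, (a) implies $\NN_x(t)\geq -A(\kappa)$ for all $x$ and $t$.
\label{thm:c}
\end{theorem}

The main content of Theorem~\ref{thm:c} is that (a) implies (b). For ancient flows with bounded nonnegative curvature operator, this was asserted by Perelman and proved by Ma-Zhang~\cite{MZ}. Here the curvature has neither a sign nor a bound.

We now describe the method and its main difficulty.
In their work on Ricci shrinkers, Li-Li-Wang~\cite{LLW} localized a conformal transformation of Z.~Zhang~\cite{Zhang}. They obtained metrics of bounded Ricci curvature around each point and used them to compare different regularity radii without any curvature condition.
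We apply their idea to $e^{f(q)-f}g$. Together with the work of Cheeger-Naber~\cite{CN}, it gives (\ref{eq:radius}) wherever $\rr$ is bounded, and it identifies the possible curvature concentrations as ALE spaces.

The finiteness of these concentrations is decided at large scales, where the conformal transformation gives no information.
The natural tool there would be Bamler's structure theory~\cite{Bam2}. It has been extended to Ricci shrinkers of unbounded curvature by Li-Wang~\cite{LW2}, but we know of no such extension for steady solitons, and we do not use it.
Instead we carry (\ref{eq:radius}) from bounded scales to all scales by an induction.

\begin{proof}[Outline of the proof of Theorem~\ref{thm:b}:]
We consider a scale-invariant integral of $|Rc|^2$ against the heat kernel, and choose a point where it is almost minimal.
If the minimum tends to zero, the rescaled flows converge to a flat incomplete spacetime which splits off a line.
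Minimality shows that the set $\{\rr<\epsilon\}$ has heat kernel measure $O(\epsilon^4)$.
On the other hand, a matrix Harnack inequality shows that this set has measure at least $c\epsilon^3$ in each incomplete time slice.
Hence almost every slice is $\R^4$, which contradicts an $\epsilon$-regularity theorem.
\end{proof}

\begin{proof}[Outline of the proof of Theorem~\ref{thm:a}:]
Theorem~\ref{thm:b} gives the entropy bound and shows that the blow-downs are smooth cylinders.
A curvature concentration has Gaussian density at most $\frac12$.
If there are infinitely many, we follow the heat kernels of two distant ones until they first come within a fixed multiple of the parabolic scale.
At that moment one of them lies in a region modeled on $S^2\times\R^2$, whose density $\frac2e$ is too large.
\end{proof}

\begin{remark}
The non-collapsing condition cannot be removed from Theorem~\ref{thm:a}. The Ricci-flat metrics of Anderson-Kronheimer-LeBrun~\cite{AKL} have unbounded curvature if their centers come in closer and closer pairs.
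Theorem~\ref{thm:c} fails in higher dimensions. The product of a Ricci-flat K3 surface and the cigar is non-collapsed, since $|Rm|\leq r^{-2}$ can hold only on balls of bounded radius, but its entropy is unbounded.
\end{remark}

\noindent\textbf{List of notations}
\begin{itemize}
\item $\psi_t$, $g(t)$, $\rr$: the flow of $\nabla f$, the Ricci flow and the curvature radius. See (\ref{eq:rdef}).
\item $P_t$, $K_t$, $\nu_{x,t}$: the heat semigroup of $\Delta_f$, its kernel and its measures. See (\ref{eq:kernel}).
\item $\phi$, $\HH$, $\NN$, $\FF$: the potential of the heat kernel and its entropies. See (\ref{eq:entropies}).
\item $\UU$, $\rho$: a local limit spacetime and its truncated radius. See Lemma~\ref{lem:limit}.
\item $\omega_4$: the volume of the unit ball in $\R^4$.
\item $C$, $c$: positive constants which depend only on $\kappa$, unless stated otherwise.
\end{itemize}

The paper is organized as follows. Section~\ref{sec:pre} contains the heat kernel estimates.
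Section~\ref{sec:conformal} treats bounded scales by the conformal transformation, and Section~\ref{sec:reg} proves the $\epsilon$-regularity theorem.
Section~\ref{sec:radius}, the core of the paper, proves Theorem~\ref{thm:b}.
Theorem~\ref{thm:c} is proved in Section~\ref{sec:entropy} and Theorem~\ref{thm:a} in Section~\ref{sec:gap}.
Section~\ref{sec:further} lists some remaining questions.

\section{Preliminaries}
\label{sec:pre}

In this section $(M^4,g,f)$ satisfies (\ref{eq:soliton}) and (\ref{eq:normal}) and is not Ricci-flat. With $\Delta_f=\Delta-\langle\nabla f,\nabla\cdot\rangle$, we have
\begin{equation}
\Delta f=-R,\qquad \Delta_f f=-1,\qquad \Delta_f R=-2|Rc|^2,\qquad |\nabla R|\leq 2|Rc|. \label{eq:identities}
\end{equation}
Let $\psi_t$ be the flow of $\nabla f$. Then $g(t)=\psi_t^*g$, $t\in\R$, is a Ricci flow. We define
\begin{equation}
\rr(x)=\sup\left\{r \;\middle|\; |Rm|\leq r^{-2} \text{ on } \psi_t(B(x,r)) \text{ for all } |t|\leq r^2\right\} \label{eq:rdef}
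\end{equation}
and $\rr(x,t)=\rr(\psi_t(x))$. The function $\rr$ is positive, finite and $1$-Lipschitz.
Comparing the metrics $g(t)$ on the ball in (\ref{eq:rdef}) and using Shi's estimates, we obtain
\begin{equation}
|\rr(\psi_t(x))-\rr(x)|\leq \frac{C|t|}{\rr(x)} \quad\text{if } |t|\leq c\,\rr^2(x),
\qquad\quad |\nabla^kRm|\leq C_k\rr^{-2-k}. \label{eq:rlip}
\end{equation}

Let $P_t=e^{t\Delta_f}$ and write
\begin{equation}
P_tu(x)=\int_M K_t(x,y)u(y)\,dv(y)=\int_M u\,d\nu_{x,t}. \label{eq:kernel}
\end{equation}
Up to the diffeomorphism $\psi_{-t}$, the function $K_t(x,\cdot)$ is the conjugate heat kernel of the flow, based at $(x,0)$ and evaluated at time $-t$.
The operator $\Delta_f$ satisfies the curvature-dimension condition $CD(0,\infty)$. Since $|\nabla f|\leq 1$, it also satisfies $CD(-1,5)$.
We use the following standard consequences.

First, each $\nu_{x,t}$ is a probability measure, balls of bounded radius are uniformly doubling, and volumes grow at most exponentially~\cite{WW}.
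For $0<t\leq T$ and $d=d(x,y)$, we have (cf.~\cite{JLZ})
\begin{equation}
\frac{e^{-Cd^2/t}}{C|B(x,\sqrt t)|}\leq K_t(x,y)\leq \frac{Ce^{-d^2/(Ct)}}{|B(x,\sqrt t)|},\qquad C=C(T). \label{eq:gauss}
\end{equation}
By the local gradient estimate~\cite{Wu}, $|\nabla\log K_t|$ grows at most polynomially in $d$, locally uniformly in $t>0$.
Second, we have (cf.~\cite[Chapters 3--5]{BGL})
\begin{align}
&|\nabla P_tu|\leq P_t|\nabla u|,\qquad 2t|\nabla P_tu|^2(x)\leq \Var_{\nu_{x,t}}(u)\leq 2tP_t|\nabla u|^2(x), \label{eq:BE}\\
&P_t(\log u)(x)\leq \log P_tu(y)+\frac{d^2(x,y)}{4t}\qquad (u>0). \label{eq:logH}
\end{align}
In particular, the Wasserstein distance $W_1(\nu_{x,t+s},\nu_{y,t'+s})$ is non-increasing in $s$. By (\ref{eq:identities}),
\begin{equation}
\int f\,d\nu_{x,t}=f(x)-t. \label{eq:meanf}
\end{equation}

The next three lemmas are due to Perelman~\cite{Pe} and Bamler~\cite{Bam1} for flows of bounded curvature. We include proofs which need no curvature bound.

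\begin{lemma}
For each $x$ and $t$ there is a point $z$, called a center of $\nu_{x,t}$, such that $\int d^2(z,\cdot)\,d\nu_{x,t}\leq 20t$.
\label{lem:center}
\end{lemma}

\begin{proof}
Let $\gamma:[0,d]\to M$ be a minimizing geodesic from $y_1$ to $y_2$. The second variation formula with the test functions $\cos\frac{\pi s}{2d}$ and $\sin\frac{\pi s}{2d}$ gives
\[
(\Delta_{y_1}+\Delta_{y_2})d\leq \frac{3\pi^2}{4d}-\int_\gamma Rc(\dot\gamma,\dot\gamma)
\]
in the barrier sense. By (\ref{eq:soliton}), the drift terms cancel the integral.
Hence $(\Delta_{f,y_1}+\Delta_{f,y_2})d^2\leq \frac32\pi^2+4<20$ in the sense of distributions.
In view of (\ref{eq:gauss}), we can integrate this and obtain $\iint d^2\,d\nu_{x,t}\,d\nu_{x,t}\leq 20t$.
\end{proof}

Write $K_t(x,\cdot)=(4\pi t)^{-2}e^{-\phi}$ and $\nu=\nu_{x,t}$, and define
\begin{equation}
\HH_x(t)=-\int\log K_t\,d\nu,\qquad \NN_x(t)=\int\phi\,d\nu-2,\qquad \FF_x(t)=\int(|\nabla\phi|^2+R)\,d\nu. \label{eq:entropies}
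\end{equation}
Thus $\HH_x=\NN_x+2+2\log(4\pi t)$.
Suppose that $\lambda_i\to0$ and that a sequence $(M_i,\lambda_i^{-2}g_i,x_i)$ converges smoothly to a complete Ricci-flat manifold $(X,x)$.
The rescaled drift tends to zero, so (\ref{eq:gauss}) and dominated convergence give
\begin{equation}
\NN_{x_i}(\lambda_i^2t)\to \NN^X_x(t), \label{eq:Nconv}
\end{equation}
where $\NN^X$ is the Nash entropy of the ordinary heat kernel of $X$. In particular, $\NN_x(0^+)=0$.

\begin{lemma}
We have
\begin{equation}
\HH_x'=\FF_x,\qquad \FF_x'=-2\int|Rc+\Hess\phi|^2d\nu,\qquad \partial_tP_tR=-2P_t|Rc|^2. \label{eq:derivs}
\end{equation}
The function $\NN_x$ is non-increasing, and
\begin{equation}
P_tR(x)\leq\FF_x(t)\leq\frac2t,\qquad \Var_\nu(\phi)\leq4,\qquad \int_t^\infty\!\!\int|\Hess\phi|^2d\nu\,ds\leq\frac4t. \label{eq:bounds}
\end{equation}
The function $\WW_x=(t\NN_x)'$ satisfies
\begin{equation}
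\WW_x'=-2t\int\Big|Rc+\Hess\phi-\frac{g}{2t}\Big|^2d\nu,\qquad 2\NN_x(2t)\leq\WW_x(t)\leq0. \label{eq:W}
\end{equation}
\label{lem:perelman}
\end{lemma}

\begin{proof}
The function $u=e^fK_t(x,\cdot)$ solves $\partial_tu=\Delta_fu$, and $\Hess\log u=-(Rc+\Hess\phi)$. The Bochner formula gives
\[
(\partial_t-\Delta_f)(u\log u)=-\frac{|\nabla u|^2}{u},\qquad (\partial_t-\Delta_f)\frac{|\nabla u|^2}{u}=-2u|\Hess\log u|^2.
\]
We integrate these against $\chi^2e^{-f}dv$, where $\chi$ is a $1$-Lipschitz cutoff function, and integrate by parts once.
The terms containing $\nabla\chi$ are bounded by a small multiple of $\int\chi^2|\Hess\log u|^2d\nu$, plus the $\nu$-integral of a polynomially growing function over the support of $\nabla\chi$.
So the Hessian term is locally integrable in time, and the terms containing $\nabla\chi$ vanish as $\chi\to1$.
Since $\int\langle\nabla\phi,\nabla f\rangle d\nu=-\int R\,d\nu$, we have $\int|\nabla\log u|^2d\nu=\FF_x+1$.
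Together with (\ref{eq:meanf}), this proves the first two formulas in (\ref{eq:derivs}). The third follows in the same way from (\ref{eq:identities}).

As $\int(R+\Delta\phi)d\nu=\FF_x$, we get $\FF_x'\leq-\frac12\FF_x^2$. Hence $\FF_x\leq\frac2t$ and $\NN_x'=\FF_x-\frac2t\leq0$.
The rest of (\ref{eq:bounds}) follows from (\ref{eq:BE}) and (\ref{eq:derivs}), and the formula for $\WW_x'$ is a direct calculation.
Finally, $\WW_x\leq\NN_x\leq0$, and so $2t\NN_x(2t)=\int_0^{2t}\WW_x\leq t\WW_x(t)$.
\end{proof}

\begin{lemma}
As a function of $(x,t)$, the Nash entropy satisfies
\begin{equation}
|\nabla\NN|\leq\sqrt{\frac2t},\qquad -\frac2t\leq(\partial_t-\Delta_f)\NN\leq0. \label{eq:Nlip}
\end{equation}
Furthermore, we have
\begin{equation}
|B(x,\sqrt t)|\leq Ce^{\NN_x(t)}t^2\leq Ct^2. \label{eq:vol}
\end{equation}
\end{lemma}

\begin{proof}
The lower bound for the variance in (\ref{eq:BE}) means that $\int K_t^{-1}(\partial_eK_t)^2dv\leq\frac1{2t}$ for each unit vector $e$ at $x$.
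We have
\[
\partial_e\NN=\int(\phi-\NN-2)\,\partial_eK_t\,dv,\qquad (\partial_t-\Delta_f)\HH=\int K_t^{-1}|\nabla_xK_t|^2dv.
\]
So (\ref{eq:Nlip}) follows from the Cauchy-Schwarz inequality and (\ref{eq:bounds}).

Applying (\ref{eq:logH}) to $w=K_t(x,\cdot)$, we get $P_tw\geq e^{-\HH_x(t)-1/4}$ on $B(x,\sqrt t)$.
Since $\Delta_fe^f=-Re^f\leq0$, we have $P_te^f\leq e^f$. The symmetry of $P_t$ with respect to $e^{-f}dv$ then gives $\int P_tw\,dv\leq\int w\,dv=1$. This proves (\ref{eq:vol}).
\end{proof}

Let $Y$ be either $\R^4$ or a round cylinder $S^2\times\R^2$, and put $a_Y=0$ or $a_Y=\log\frac2e$ respectively.
By Li-Wang~\cite{LW1}, the entropy of a shrinker is a logarithmic Sobolev constant at all scales. That is, for all $t>0$ and all compactly supported Lipschitz $w$ with $\int w^2dv_Y=1$,
\begin{equation}
\int_Y\left\{t(4|\nabla w|^2+R_Yw^2)-w^2\log w^2\right\}dv_Y-2\log(4\pi t)-4\geq a_Y. \label{eq:LSI}
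\end{equation}

\begin{lemma}
Let $\delta>0$ be small and $L=\delta^{-1/2}$. Suppose that $\nu_{x,t}(B(z,L\sqrt t))\geq1-\delta$.
Suppose also that $B(z,3L\sqrt t)$ embeds in $Y$ so that $(1-\delta)g\leq g_Y\leq(1+\delta)g$ and $tR_Y\leq tR+\delta$. Then
\[
\NN_x(t)\geq a_Y-C\sqrt\delta
\]
for a universal constant $C$.
\label{lem:LS}
\end{lemma}

\begin{proof}
Let $\chi$ equal $1$ on $B(z,L\sqrt t)$ and $0$ outside $B(z,2L\sqrt t)$, with $t|\nabla\chi|^2\leq\delta$.
Put $w^2=\chi^2K_t/m$, where $m=\int\chi^2K_t\,dv_Y=1+O(\delta)$. Since $t\FF_x\leq2$, we have
\[
t\int(4|\nabla w|^2+R_Yw^2)\,dv_Y\leq2+C\sqrt\delta.
\]
The density of $w^2dv_Y$ with respect to $\nu$ differs from $1$ by at most $C\sqrt\delta$ in $L^2(\nu)$.
Using $\Var_\nu(\phi)\leq4$ and $-\chi^2\log\chi^2\leq1-\chi^2$, we obtain
\[
-\int w^2\log w^2dv_Y-2\log(4\pi t)\leq\int\phi\,d\nu+C\sqrt\delta=\NN_x(t)+2+C\sqrt\delta.
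\]
We add these two inequalities and apply (\ref{eq:LSI}).
\end{proof}

\section{Conformal transformation}
\label{sec:conformal}

Following Li-Li-Wang~\cite{LLW}, we normalize the conformal factor at a point $q$. For $\lambda\in(0,1]$, we set
\[
b=\frac{f-f(q)}{\lambda},\qquad \bar g=\lambda^{-2}e^{-\lambda b}g.
\]
The formulas for a conformal change, together with (\ref{eq:soliton}) and (\ref{eq:identities}), give
\begin{equation}
\overline{Rc}=\frac{\lambda^2}{2}\left(db\otimes db-e^{\lambda b}\bar g\right),\qquad \bar\Delta b=-\lambda e^{\lambda b}. \label{eq:system}
\end{equation}
On $B(q,\lambda)$ we have $|b|\leq1$ and $|db|_{\bar g}\leq C$. So $\bar g$ is uniformly equivalent to $\lambda^{-2}g$ there, and $|\overline{Rc}|_{\bar g}\leq C\lambda^2$.

We recall the structure of a Gromov-Hausdorff limit of volume non-collapsed four-dimensional balls with bounded Ricci curvature (cf.~\cite{CN}, together with~\cite{An} and~\cite{BKN}).
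Its singular set is discrete. At a singular point, the rescaled annuli converge in $C^{1,\alpha}$ to those of $\R^4/\Gamma$, where $\Gamma\neq\{1\}$ acts freely on $S^3$.
On the regular part the convergence is $C^{1,\alpha}$ in harmonic coordinates, and the volumes of balls converge.

\begin{proposition}
Let $(M_i,g_i,f_i)\in\MM(\kappa)$, $x_i\in M_i$ and $\lambda_i\in(0,1]$. Suppose that $\lambda_i^{-4}|B(x_i,\lambda_i)|$ is bounded away from zero, and put $b_i=\lambda_i^{-1}(f_i-f_i(x_i))$.
Then a subsequence of $(M_i,\lambda_i^{-2}g_i,x_i,b_i)$ converges to a complete space $(X,g_\infty,x,b)$ with the structure just described.
The convergence is smooth on the regular part. If $\lambda_i\to0$, then $g_\infty$ is Ricci-flat.
\label{prop:orbifold}
\end{proposition}

\begin{proof}
By the doubling property, all rescaled unit balls at a bounded distance from $x_i$ are uniformly non-collapsed.
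On each of them we apply the result above to the metric $\bar g$ normalized at its center. The conformal factors are uniformly Lipschitz, so they do not change the tangent cones.

Around a regular point we use harmonic coordinates of $\bar g$, as in~\cite[Section 4]{LLW}. In these coordinates (\ref{eq:system}) is an elliptic system for the pair $(\bar g,b)$.
The second equation bounds $b$ in $C^{2,\alpha}$, the first then bounds $\bar g$ in $C^{2,\alpha}$, and iteration bounds all derivatives.
The last statement is clear from (\ref{eq:system}).
\end{proof}

We shall use the following observation several times. A complete flat four-manifold which is a smooth limit of $\kappa$-noncollapsed manifolds has Euclidean volume growth, and is therefore $\R^4$.

\begin{lemma}
For each $s>0$ there is $c=c(s,\kappa)>0$ such that $R\geq c$ on $\{\rr\leq s\}$, for every soliton in $\MM(\kappa)$.
\label{lem:base}
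\end{lemma}

\begin{proof}
Otherwise there are points $x_i\in M_i$ with $\rr(x_i)\leq s$ and $R(x_i)\to0$.
Let $\lambda_i$ be the largest $\lambda\in(0,1]$ with $|B(x_i,\lambda)|\geq\frac12\omega_4\lambda^4$, and apply Proposition~\ref{prop:orbifold}.

Since $R\geq P_tR$, the lower bound in (\ref{eq:gauss}) shows that the average of $R$ over $B(x_i,D\lambda_i)$ is at most $C(D)R(x_i)$, for every $D$.
By (\ref{eq:normal}) and $\Delta f=-R$, we get $|\nabla b|=1$ and $\Delta b=0$ on the regular part of $X$.
This part is Ricci-flat. Indeed, either $\lambda_i\to0$, or it is a steady soliton with $R=0$ and (\ref{eq:identities}) applies.
The Bochner formula now shows that $\nabla b$ is parallel.

A group acting freely on $S^3$ fixes no vector unless it is trivial. Hence $X$ has no singular points.
It is the product of a line and a Ricci-flat three-manifold, so it is flat, and thus $X=\R^4$.
Consequently $\lambda_i^{-4}|B(x_i,\lambda_i)|\to\omega_4$, which forces $\lambda_i=1$ for large $i$.
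Therefore $|Rm|\to0$ on $B(x_i,D)$ for every $D$. Since $|\nabla f|\leq1$, this gives $\rr(x_i)\to\infty$, a contradiction.
\end{proof}

A similar argument settles the Ricci-flat case of Theorem~\ref{thm:a}.

\begin{lemma}
A complete non-compact $\kappa$-noncollapsed Ricci-flat four-manifold $X$ is ALE. In particular, it has bounded curvature. If it is not flat, then its asymptotic volume ratio lies in $(0,\frac12]$.
\label{lem:ALE}
\end{lemma}

\begin{proof}
Suppose that the asymptotic volume ratio is zero. Let $\gamma$ be a ray, and define $\lambda_s$ by $|B(\gamma(s),\lambda_s)|=\frac12\omega_4\lambda_s^4$.
Since $B(\gamma(s),\lambda_s)\subset B(\gamma(0),s+\lambda_s)$, we have $\lambda_s/s\to0$.
So a limit of $(X,\lambda_s^{-2}g,\gamma(s))$ contains a line, and it splits by Cheeger-Colding~\cite{CC}.
Its singular set is discrete and invariant along the line, hence empty. The limit is therefore flat, and so it is $\R^4$. This contradicts the choice of $\lambda_s$.

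Thus $X$ has Euclidean volume growth. By Cheeger-Naber~\cite{CN}, it is ALE, with cone $\R^4/\Gamma$ at infinity. Its asymptotic volume ratio is $|\Gamma|^{-1}$, which equals $1$ only if $X$ is flat.
\end{proof}

\section{A local regularity theorem}
\label{sec:reg}

The following theorem is modeled on those of Hein-Naber~\cite{HN} and Bamler~\cite{Bam1}.

\begin{theorem}
There is $\epsilon_0=\epsilon_0(\kappa)\in(0,1)$ such that on each soliton in $\MM(\kappa)$,
\[
\NN_x(t)\geq-\epsilon_0\quad\Longrightarrow\quad\rr(x)\geq\epsilon_0\sqrt t.
\]
\label{thm:eps}
\end{theorem}

\begin{proof}
Otherwise, after parabolic rescaling, there are flows $g_i(t)$ and points $z_i=(x_i,0)$ with $\rr(z_i)\to0$ and $\NN_{x_i}(1)\to0$.
Put $\NN^*(y,t)=\NN_{\psi_t(y)}(1+t)$. By (\ref{eq:Nlip}), both $|\nabla\NN^*|$ and $|(\partial_t-\Delta)\NN^*|$ are bounded for $|t|\leq\frac12$.

On spacetime we consider the metric $G=\rr^{-2}g(t)+\rr^{-4}dt^2$. By (\ref{eq:rlip}), $\log\rr$ is $C$-Lipschitz with respect to $G$.
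On a $G$-ball of small fixed radius about a point $z$ with $\rr(z)\leq1$, the oscillation of $\NN^*$ is at most $C\rr(z)$.
In space this is the gradient bound. In time it follows by differentiating the average of $\NN^*$ against a fixed bump function of width $c\,\rr(z)$.

Choose $k_i\to\infty$ so slowly that $e^{k_i^2}\rr(z_i)\to0$. Start from $z_i$. If there is a point within $G$-distance $k_i$ at which $\rr$ is less than half of its current value, move to that point, and repeat.
The steps are summable, so the points $\psi_t(y)$ stay in a compact subset of $M_i$. Hence the process stops at some point $z_i'$.
The total changes of $t$ and of $\NN^*$ are at most $Ce^{Ck_i}\rr(z_i)\to0$.
Thus the Nash entropy at $z_i'$ tends to $0$, uniformly at all scales up to $\frac12$.

We now rescale so that $\rr(z_i')=1$ and shift $z_i'$ to time $0$. Then $\rr\geq\frac12$ on the $G$-ball of radius $k_i$.
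By the non-collapsing condition and Hamilton's compactness theorem, a subsequence converges to a complete eternal flow with bounded curvature.
The conjugate heat kernels based at $z_i'$ converge to a positive solution. By (\ref{eq:W}), its potential satisfies
\[
Rc+\Hess\phi=\frac{g}{2|t|}\qquad\text{for } t<0.
\]
The field $\nabla\phi$ grows at most linearly, so the limit flow is self-similar and $|t|\sup|Rm|$ is constant for $t<0$.
Since the curvature is bounded up to $t=0$, this constant is zero. By the uniqueness theorem of Chen-Zhu~\cite{CZ}, the limit is flat for all times. This contradicts $\rr(z_i')=1$.
\end{proof}

At large scales we shall work with limits of the regular regions only.

\begin{lemma}
Let $(M_i,g_i,f_i)\in\MM(\kappa)$ and $\lambda_i\to\infty$. Rescale the flows parabolically by $\lambda_i^{-1}$, and put $\rho_i=\min\{\rr,1\}$ for the rescaled flows.
Let $z_i$ be spacetime points with bounded times and $\inf_i\rho_i(z_i)>0$.
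Then a subsequence, based at $z_i$, converges smoothly to a Ricci flow spacetime $\UU$, possibly incomplete, and $\rho_i$ converges to a positive function $\rho$. The following properties hold.
\begin{itemize}
\item[(a).] In each time slice, $\rho$ is $1$-Lipschitz, and closed balls about $y$ of radius less than $\rho(y)$ are compact.
\item[(b).] Each component of a time slice is a Riemannian product $\R\times Z^3$, and $\rho$ is constant along $\R$. Up to additive constants, the first coordinate is the limit of $\lambda_i^{-1}f_i\circ\psi_t$.
\item[(c).] Conjugate heat kernels based at time $0$ subconverge smoothly on $\UU\cap\{t<0\}$. On each component of a time slice, the limit is either positive or zero.
\item[(d).] There is a locally finite partition of unity $\{\chi_j\}$ on $\UU$, with compact supports and bounded overlap, such that $\rho$ is comparable to a number $\rho^{(j)}$ on the support of $\chi_j$ and $|\partial_t\chi_j|+|\nabla^2\chi_j|\leq C(\rho^{(j)})^{-2}$.
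\end{itemize}
\label{lem:limit}
\end{lemma}

\begin{proof}
The metrics $\rho_i^{-2}g_i(t)+\rho_i^{-4}dt^2$ are complete, and $\log\rho_i$ is uniformly Lipschitz with respect to them.
On their balls of bounded radius about $z_i$, the flows are non-collapsed and all curvature derivatives are bounded.
The usual patching of local limits (cf.~\cite{KL}) gives $\UU$ and (a). A maximal separated net for the limit of these metrics gives (d).

On a rescaled slice, the function $b_i=\lambda_i^{-1}f_i\circ\psi_t$ satisfies
\[
|\nabla b_i|^2=1-\lambda_i^{-2}R,\qquad \Hess b_i=-\lambda_i^{-1}Rc,
\]
where the curvatures are the rescaled ones. So $\nabla b_i$ converges to a parallel unit field with a potential.
Flowing along $\nabla b_i$ for time $s$ amounts to a shift of the rescaled time by $s/\lambda_i\to0$. By (\ref{eq:rlip}), $\rho$ is invariant under the limit field.
Hence this field is complete, and (b) follows.

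The kernels have mass one on each slice. So (c) follows from interior parabolic estimates and the strong maximum principle.
\end{proof}

\section{Estimate of the curvature radius}
\label{sec:radius}

In this section we prove Theorem~\ref{thm:b}. Fix $T=8\epsilon_0^{-2}$ and define the scale-invariant quantity
\[
E(x)=\rr^2(x)\int_0^{T\rr^2(x)}P_t|Rc|^2(x)\,dt.
\]
Let $Q(s)$ be the infimum of $E(x)$ over all solitons in $\MM(\kappa)$ and all points with $1\leq\rr(x)\leq s$.
For such a point, Lemma~\ref{lem:base} bounds $|Rc|^2\geq\frac14R^2$ from below on $B(x,1)$. By (\ref{eq:gauss}), we conclude that $Q(s)>0$ for every $s$.

\begin{proposition}
We have $\inf_{s\geq1}Q(s)>0$.
\label{prop:Q}
\end{proposition}

\begin{proof}
Otherwise there are $s_i\to\infty$ and points $x_i\in M_i$ such that
\[
1\leq\lambda_i:=\rr(x_i)\leq s_i,\qquad E(x_i)\leq2Q_i,\qquad Q_i:=Q(s_i)\to0.
\]
Since $Q$ is positive, $\lambda_i\to\infty$. We rescale so that $\rr(x_i)=1$, and apply Lemma~\ref{lem:limit} at $(x_i,0)$.
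Let $K$ be the limit of the conjugate heat kernels based at these points. We write $\tau=-t$ and $d\nu_\tau=K\,dv$, and $K=(4\pi\tau)^{-2}e^{-\phi}$ where $K>0$.
From now on, $\tau$ ranges over $(0,\frac T2)$. In the rescaled metrics we have
\begin{equation}
\int_0^TP_t|Rc|^2(x_i)\,dt\leq2Q_i\to0. \label{eq:small}
\end{equation}
So $Rc=0$ on $\{K>0\}$. By Lemma~\ref{lem:limit}(b), the limit flow is flat and static on this set.

\medskip
\textit{Step 1. For all $\epsilon>0$ we have}
\begin{equation}
\int_0^{T/2}\nu_\tau(\{\rho<\epsilon\})\,d\tau\leq C\epsilon^4. \label{eq:codim}
\end{equation}

It suffices to consider $\epsilon\leq\frac12$. Let $A_\epsilon=\{\frac\epsilon2<\rr<\epsilon\}\subset M_i$.
For large $i$, the points of $A_\epsilon$ have unscaled radius in $[1,s_i]$. By the definition of $Q_i$,
\[
\int_0^{T\epsilon^2}P_s|Rc|^2ds\geq Q_i\epsilon^{-2}\quad\text{on } A_\epsilon.
\]
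The semigroup property and (\ref{eq:small}) give
\[
Q_i\epsilon^{-2}\int_0^{T/2}\nu_{x_i,t}(A_\epsilon)\,dt
\leq\int_0^{T/2}\!\!\int_0^{T\epsilon^2}P_{t+s}|Rc|^2(x_i)\,ds\,dt\leq2T\epsilon^2Q_i.
\]
The factor $Q_i$ cancels. We pass to the limit and sum over the scales $(2/3)^j\epsilon$, $j\geq0$, to obtain (\ref{eq:codim}).

\medskip
\textit{Step 2. Each $\nu_\tau$ has mass one.}

Let $\eta_{\epsilon,J}$ be the sum of those $\chi_j$ with $j\leq J$ and $\rho^{(j)}\geq\epsilon$.
It has compact support, and its derivatives in Lemma~\ref{lem:limit}(d) are bounded by $C\epsilon^{-2}$.
As $J\to\infty$, it converges locally to a function which equals $1$ on $\{\rho\geq C\epsilon\}$.
So dominated convergence shows that, for every integrable $v\geq0$,
\begin{equation}
\limsup_{J\to\infty}\iint v\left(|\partial_t\eta_{\epsilon,J}|+|\Delta\eta_{\epsilon,J}|\right)\leq C\epsilon^{-2}\iint_{\{\rho<C\epsilon\}}v. \label{eq:cutoff}
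\end{equation}
For small $\epsilon$ and large $J$, the function $\eta=\eta_{\epsilon,J}$ equals $1$ near the base point. Then
\[
\int\eta\,d\nu_\tau=1+\int_0^\tau\!\!\int(\Delta-\partial_t)\eta\,d\nu_\sigma\,d\sigma,
\]
since this identity holds along the sequence. By (\ref{eq:cutoff}) with $v=K$ and by (\ref{eq:codim}), the last term is $O(\epsilon^2)$ as $J\to\infty$. This proves Step 2.

\medskip
\textit{Step 3. On $\{K>0\}$ we have}
\begin{equation}
\Hess\phi\leq\frac{g}{2\tau}. \label{eq:harnack}
\end{equation}

This is Hamilton's matrix Harnack inequality~\cite{Ham}. The point is that it survives the incompleteness of $\UU$.
Fix $\delta>0$ and put
\[
h=-\log(K+\delta),\qquad B=\tau^2\Hess h-\frac\tau2g,\qquad v=(K+\delta)\,\lambda_{\max}(B)_+.
\]
On $\{K>0\}$ the metric is flat and static, and $\partial_\tau h=\Delta h-|\nabla h|^2$. Hence
\[
\left(\partial_\tau-\Delta+2\nabla_{\nabla h}\right)B=-2\left(\tau\Hess h-\frac g2\right)^2\leq0.
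\]
For each local parallel unit field $e$, the function $(K+\delta)B(e,e)$ is therefore a subsolution of $\partial_\tau-\Delta$.
So is the supremum $v$, in the sense of distributions.
At a zero of $K$ we have $\Hess h\leq0$, so $v$ vanishes near $\{K=0\}$. Thus $v$ is a subsolution on all of $\UU\cap\{0<\tau<\frac T2\}$.

With $a=K/(K+\delta)$ we have $\Hess h=a\Hess\phi-a(1-a)\,d\phi\otimes d\phi$. Consequently,
\[
0\leq v\leq\tau^2|\Hess\phi|\,K.
\]
By (\ref{eq:bounds}) and Fatou's lemma, $\int_\sigma^{T/2}\int|\Hess\phi|^2d\nu_\tau d\tau\leq4/\sigma$ for every $\sigma>0$.
So $\tau^2|\Hess\phi|$ lies in $L^2(d\nu_\tau d\tau)$, and $\int v\,dv\to0$ along some sequence of times $\tau\to0$.
By (\ref{eq:codim}) and the Cauchy-Schwarz inequality,
\[
\epsilon^{-2}\iint_{\{\rho<C\epsilon\}}v\leq C\left(\iint_{\{\rho<C\epsilon\}}\tau^4|\Hess\phi|^2d\nu_\tau d\tau\right)^{\frac12}\to0\quad\text{as }\epsilon\to0.
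\]
We test the inequality $(\partial_\tau-\Delta)v\leq0$ with $\eta_{\epsilon,J}$ and use (\ref{eq:cutoff}).
Letting $J\to\infty$ and then $\epsilon\to0$, we find that $\int v\,dv$ is non-increasing in $\tau$. Hence $v\equiv0$. Now (\ref{eq:harnack}) follows as $\delta\to0$.

\medskip
\textit{Step 4. For almost every $\tau$, each component of the time slice on which $K>0$ is complete.}

By (\ref{eq:codim}), we have $\int\rho^{-7/2}d\nu_\tau<\infty$ for almost every $\tau$. Fix such a $\tau$ and such a component $\R\times Z$, and suppose that $Z$ is incomplete.
Pick $y\in Z$. Let $\ell<\infty$ be the largest radius such that $\exp_y$ is defined on the open ball $B_\ell\subset T_yZ$.
Then there is a unit-speed geodesic $\gamma:[0,\ell)\to Z$ from $y$ which cannot be extended. By Lemma~\ref{lem:limit}(a), $\rho(\gamma(s))\leq\ell-s$.

Integrating (\ref{eq:harnack}) along the geodesics in $Z$ which start from $y$, we see that $\phi$ is bounded above on $[0,1]\times\exp_y(B_\ell)$. So $K\geq c'>0$ on this set.
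For each small $\epsilon$, choose $s$ with $\rho(\gamma(s))=\epsilon$. Then $s\leq\ell-\epsilon$.
Since $Z$ is flat, $\exp_y$ is a local isometry, and so $\exp_y(B_\ell)$ contains the ball $B'=B_Z(\gamma(s),\frac\epsilon2)$.
By the non-collapsing condition, $|B'|\geq c\epsilon^3$. Moreover, $\rho<2\epsilon$ on $[0,1]\times B'$. Therefore
\[
\int\rho^{-7/2}d\nu_\tau\geq cc'\epsilon^{-1/2}
\]
for all small $\epsilon$, which is impossible.

\medskip
\textit{Step 5. Conclusion.}

By Steps 2 and 4, there is $\tau\in(\frac T4,\frac T2)$ whose time slice has a complete flat component of positive $\nu_\tau$-measure.
This component is a pointed smooth limit of the slices at time $-\tau$, so it is $\R^4$.
Some ball in it has positive measure. Hence the centers of $\nu_{x_i,\tau}$ stay at a bounded distance from that ball.
Lemma~\ref{lem:center} and Lemma~\ref{lem:LS}, with $Y=\R^4$ and $\delta$ arbitrarily small, now give $\NN_{x_i}(\tau)\to0$.
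By Theorem~\ref{thm:eps}, $\rr(x_i)\geq\epsilon_0\sqrt\tau>\sqrt2$ for large $i$. This contradicts $\rr(x_i)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:b}:]
If $\rr(x)\leq1$, we apply Lemma~\ref{lem:base}. If $\rr(x)\geq1$, then (\ref{eq:derivs}) and Proposition~\ref{prop:Q} give
\[
R(x)\geq2\int_0^\infty P_t|Rc|^2(x)\,dt\geq2E(x)\,\rr^{-2}(x)\geq c\,\rr^{-2}(x).
\]
This proves (\ref{eq:radius}). The last statement of the theorem follows from (\ref{eq:rlip}).
\end{proof}

\section{Entropy and blow-down limits}
\label{sec:entropy}

Let $(M,g,f)\in\MM(\kappa)$, and let $z$ be a center of $\nu_{x,t}$. By Lemma~\ref{lem:center} and (\ref{eq:bounds}), the set
\begin{equation}
S_t=B(z,9\sqrt t)\cap\{R\leq8/t\}\qquad\text{satisfies}\qquad\nu_{x,t}(S_t)\geq\tfrac12. \label{eq:good}
\end{equation}
By Theorem~\ref{thm:b}, we have $\rr\geq c\sqrt t$ on $S_t$ whenever $t\geq C$.

\begin{proof}[Proof of Theorem~\ref{thm:c}:]
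Assume (a), and let $t\geq C$ and $y\in S_t$. The non-collapsing condition gives $|B(y,\sqrt t)|\geq ct^2$. So $\NN_y(t)\geq-C$ by (\ref{eq:vol}).
It follows from (\ref{eq:Nlip}) and Lemma~\ref{lem:center} that $\int\NN_{y'}(t)\,d\nu_{x,t}(y')\geq-C$.
The semigroup property and the concavity of $-u\log u$ imply
\[
\HH_x(2t)\geq\int\HH_{y'}(t)\,d\nu_{x,t}(y').
\]
Thus $\NN_x(2t)\geq-A(\kappa)$. By monotonicity, this bound holds at all scales. In particular, (b) holds.

Assume (b). By (\ref{eq:Nlip}) and monotonicity, there is $A$ such that $\NN_y(t)\geq-A$ for all $y$ and $t$.
We argue as in~\cite{CMZ2}. Let $w\in C_c^\infty(M)$ with $\int w^2dv=1$, and let $\tau>0$.
Define $\HH(t)$ and $\FF(t)$ as in (\ref{eq:entropies}) for the density $\int K_t(x,\cdot)w^2(x)\,dv(x)$.
The proof of Lemma~\ref{lem:perelman} gives $\HH'=\FF$ and $\FF'\leq-\frac12\FF^2$. Hence
\[
(\tau+t)\FF(t)+\HH(t)-2\log(4\pi(\tau+t))-4
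\]
is non-increasing. By the first inequality in (\ref{eq:BE}), $\FF(t)\leq\int(4|\nabla w|^2+Rw^2)dv$.
So the limit of this quantity as $t\to0$ is at most Perelman's functional of $w$ at scale $\tau$.
By concavity, $\HH(t)\geq2\log(4\pi t)+2-A$, so its limit as $t\to\infty$ is at least $-A-2$. This proves (c).

Finally, (c) implies (a) by Perelman's no local collapsing argument~\cite[Section 4]{Pe}, which uses only a test function supported in the given ball.
\end{proof}

For singularity models, the next statement goes back to Bamler-Chow-Deng-Ma-Zhang~\cite{BCDMZ}, who use the theory of~\cite{Bam2}.

\begin{proposition}
Let $(M,g,f)\in\MM(\kappa)$, $x\in M$ and $t_i\to\infty$. Let $z_i$ be a center of $\nu_{x,t_i}$.
Then a subsequence of $(M,t_i^{-1}g,z_i)$ converges smoothly to a complete Ricci shrinker $\R\times Z^3$, with $Rc+\Hess\phi=\frac g2$.
The functions $t_i^{-1/2}(f-f(z_i))$ converge to the first coordinate, and $\nu_{x,t_i}$ converges to the probability measure $(4\pi)^{-2}e^{-\phi}dv$.
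\label{prop:blowdown}
\end{proposition}

\begin{proof}
By (\ref{eq:good}) and (\ref{eq:vol}), there is $y_i\in S_{t_i}$ with $K_{t_i}(x,y_i)\geq ct_i^{-2}$.
We apply Lemma~\ref{lem:limit} with $\lambda_i=\sqrt{t_i}$, at the point of the slice $-t_i$ which corresponds to $y_i$.
Let $\Omega=\R\times Z$ be the component of the limit slice which contains the base point. The limit kernel is positive on $\Omega$.

By Theorem~\ref{thm:c} and (\ref{eq:W}), the monotone function $\WW_x$ is bounded. So $\WW_x(t_i/2)-\WW_x(2t_i)\to0$.
The convergence is smooth in spacetime, and hence (\ref{eq:W}) gives $Rc+\Hess\phi=\frac g2$ on $\Omega$.
Therefore $R+|\nabla\phi|^2-\phi$ is constant. Since $R\geq0$, both $\phi$ and $R$ are bounded on bounded subsets of $\Omega$.
By Theorem~\ref{thm:b}, $\rho$ is bounded away from zero on such subsets. So $\Omega$ is complete.
Finally, $d(y_i,z_i)\leq9\sqrt{t_i}$, and Lemma~\ref{lem:center} shows that no mass is lost in the limit.
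\end{proof}

\section{Entropy gap and boundedness of curvature}
\label{sec:gap}

The proof of Theorem~\ref{thm:a} uses the numerical gap
\begin{equation}
\log\frac12<-\frac12<\log\frac2e. \label{eq:gap}
\end{equation}

\begin{lemma}
If $(M,g,f)\in\MM(\kappa)$ has unbounded curvature, then there is a divergent sequence of points $x_j$ such that $\NN_{x_j}(t)\leq-\frac12$ for all $t\geq1$.
\label{lem:bubble}
\end{lemma}

\begin{proof}
By the standard point selection, there are points $x_j$ with $\lambda_j=|Rm|^{-1/2}(x_j)\to0$ and $|Rm|\leq4\lambda_j^{-2}$ on $B(x_j,j\lambda_j)$.
By the non-collapsing condition and Proposition~\ref{prop:orbifold}, a subsequence of $(M,\lambda_j^{-2}g,x_j)$ converges smoothly to a complete Ricci-flat manifold $(X,x)$.
It is non-compact, non-flat and $\kappa$-noncollapsed. By Lemma~\ref{lem:ALE}, its asymptotic volume ratio $\theta$ lies in $(0,\frac12]$.

By a theorem of Ni~\cite{Ni}, $\NN^X_x(t)\to\log\theta$ as $t\to\infty$. So $\NN^X_x(t_0)<-\frac12$ for some $t_0$.
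By (\ref{eq:Nconv}), $\NN_{x_j}(\lambda_j^2t_0)\leq-\frac12$ for large $j$. The lemma follows from the monotonicity of $\NN$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:a}:]
By Lemma~\ref{lem:ALE}, we may assume that $(M,g,f)\in\MM(\kappa)$. The orientable cover is also $\kappa$-noncollapsed, so we may assume that $M$ is orientable.
Suppose that the curvature is unbounded, and let $x_0,x_1,\dots$ be given by Lemma~\ref{lem:bubble}.
In this proof, $C$ is a universal constant and $\Lambda$ is a large universal constant to be fixed at the end.

\medskip
\textit{Step 1. The blow-downs at $x_0$.}

Let $\R\times Z$ be any limit given by Proposition~\ref{prop:blowdown} with $x=x_0$. Then $Z$ is a complete orientable three-dimensional shrinker.
By Cao-Chen-Zhu~\cite{CCZ}, it is one of
\[
\R^3,\qquad S^2\times\R,\qquad S^3/\Gamma,\qquad (S^2\times\R)/\Z_2,
\]
where $\Z_2$ acts by $(p,s)\mapsto(-p,-s)$.
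In the first two cases, Lemma~\ref{lem:LS} gives $\lim_{t\to\infty}\NN_{x_0}(t)\geq\log\frac2e$, which contradicts (\ref{eq:gap}).
So $Z$ is $S^3/\Gamma$ or $(S^2\times\R)/\Z_2$. In both cases its scalar curvature is a constant $R_Z\geq1$.

In the last case, we call $\Sigma=\R\times(S^2\times\{0\})/\Z_2$ the core.
The limit measure is Gaussian in the distance to $\Sigma$. So the limit of the centers lies within distance $C$ of $\Sigma$.
The complement of $\Sigma$ is isometric to an open subset of $S^2\times\R^2$.

\medskip
\textit{Step 2. Choice of scales.}

Put $a_j=f(x_j)-f(x_0)$. By (\ref{eq:meanf}), the function $f$ has the same mean with respect to $\nu_{x_0,t}$ and $\nu_{x_j,t+a_j}$.
The function
\[
D_j(t)=W_1(\nu_{x_0,t},\nu_{x_j,t+a_j})
\]
is continuous and non-increasing. Let $t_j$ be the smallest $t$ such that
\begin{equation}
1\leq t+a_j\leq4t,\qquad D_j(t)\leq\Lambda\sqrt t, \label{eq:choice}
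\end{equation}
and put $t_j'=t_j+a_j$. These three inequalities hold for all large $t$, and one of them is an equality at $t_j$.
If $t_j$ were bounded along a subsequence, then so would be $t_j'$ and $D_j(t_j)$. By (\ref{eq:gauss}), $d(x_0,x_j)$ would then be bounded. Hence $t_j\to\infty$.

Let $z_j$ and $w_j$ be centers of $\nu_{x_0,t_j}$ and $\nu_{x_j,t_j'}$. By Lemma~\ref{lem:center} and $|\nabla f|\leq1$,
\begin{equation}
|d(z_j,w_j)-D_j(t_j)|\leq C\sqrt{t_j},\qquad |f(z_j)-f(w_j)|\leq C\sqrt{t_j}. \label{eq:centers}
\end{equation}
After passing to a subsequence, $(M,t_j^{-1}g,z_j)$ converges to $(\R\times Z,z)$ as in Step 1. We may also assume that $w_j\to w$ and $t_j'/t_j\to\theta\in[0,4]$.

\medskip
\textit{Step 3. We have $0<\theta\leq2$.}

If $\theta=0$, then at the scale $\sqrt{t_j'}$ the manifold converges to $\R^4$ around $w_j$.
Lemma~\ref{lem:center} and Lemma~\ref{lem:LS} give $\NN_{x_j}(t_j')\to0$. This is impossible, because $t_j'\geq1$.

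The measures $\nu_{x_j,t_j'}$ converge to a probability measure on $\R\times Z$, and $\int R\,d\nu_{x_j,t_j'}\leq2/t_j'$ by (\ref{eq:bounds}).
In the limit we obtain $1\leq R_Z\leq2/\theta$.

\medskip
\textit{Step 4. Conclusion.}

By Step 3, the first two inequalities in (\ref{eq:choice}) are strict at $t_j$ for large $j$. So $D_j(t_j)=\Lambda\sqrt{t_j}$.
By (\ref{eq:centers}), the projections of $z$ and $w$ to $Z$ are at distance at least $\Lambda-C$.
For large $\Lambda$, this excludes $Z=S^3/\Gamma$. Thus $Z=(S^2\times\R)/\Z_2$, and the ball $B(w,\Lambda-C)$ is disjoint from the core.
This ball embeds isometrically in $S^2\times\R^2$.
We apply Lemma~\ref{lem:LS} to $\nu_{x_j,t_j'}$ with $Y=S^2\times\R^2$. By Lemma~\ref{lem:center}, we may take $\delta=C\Lambda^{-2}$, after replacing $L$ by a fixed multiple of itself. This gives
\[
\liminf_{j\to\infty}\NN_{x_j}(t_j')\geq\log\frac2e-\frac C\Lambda.
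\]
For large $\Lambda$, this contradicts Lemma~\ref{lem:bubble} and (\ref{eq:gap}). Hence the curvature is bounded.

It follows that $\inf_M\rr>0$. Then (\ref{eq:radius}) gives $\rr^{-2}\leq C'R$ on all of $M$, with $C'$ depending on the soliton. Now (\ref{eq:main}) follows from (\ref{eq:rlip}).
\end{proof}

\section{Further discussion}
\label{sec:further}

By Theorem~\ref{thm:a} and Theorem~\ref{thm:c}, results on four-dimensional steady solitons which assume bounded curvature and bounded Nash entropy now hold for all solitons in $\MM(\kappa)$.

The constants in Theorem~\ref{thm:b} and Theorem~\ref{thm:c} depend only on $\kappa$. We do not prove this for the bound in Theorem~\ref{thm:a}, since a sequence in $\MM(\kappa)$ might converge to an orbifold.
By Theorem~\ref{thm:b}, such a degeneration can occur only where $R\geq c(\kappa)$.
It is natural to ask whether the number of orbifold points is bounded in terms of $\kappa$, and whether $\MM(\kappa)$ contains only finitely many diffeomorphism types.

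The dimension is used in two essential ways. A Ricci-flat four-manifold with a parallel vector field is flat, and the three-dimensional shrinkers are classified.
In dimension five, the product of a line and an ALE space is a possible blow-up limit which our argument does not exclude.

\end{document}
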